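\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\la}{la}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Linear arboricity with an error logarithmic in the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The linear arboricity $\la(G)$ of a graph $G$ is the least number of parts in a partition of its edges into forests of paths. Akiyama, Exoo and Harary conjectured that $\la(G)\le\lceil(\Delta+1)/2\rceil$ whenever $G$ has maximum degree $\Delta$. We prove that $\la(G)\le\Delta/2+O(\log\Delta)$ for every graph. The best previous error terms were $O(\sqrt\Delta\log^4\Delta)$, due to Lang and Postle, and $O(\log n)$ for graphs on $n$ vertices, due to Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser. The proof combines random matchings that have few short cycles with an online form of the local lemma.
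\end{abstract}

\section{Introduction}

A \emph{linear forest} is a vertex-disjoint union of paths. Following Harary \cite{Ha}, the \emph{linear arboricity} $\la(G)$ of a finite simple graph $G$ is the least number of linear forests into which $E(G)$ can be partitioned.

Let $G$ have maximum degree $\Delta$. Matchings are linear forests, so Vizing's theorem gives $\la(G)\le\Delta+1$. In the other direction, a linear forest has average degree less than $2$, so a $\Delta$-regular graph needs more than $\Delta/2$ of them. Akiyama, Exoo and Harary \cite{AEH} conjectured that there is no other obstruction.

\begin{conjecture}[The linear arboricity conjecture]\label{conj}
Every graph $G$ of maximum degree $\Delta$ satisfies $\la(G)\le\lceil(\Delta+1)/2\rceil$.
\end{conjecture}

Alon \cite{Alon} proved that $\la(G)\le\Delta/2+o(\Delta)$. The error term was reduced to $O(\Delta^{2/3}\log^{1/3}\Delta)$ by Alon and Spencer \cite{AS}, to $O(\Delta^{2/3-\alpha})$ for some $\alpha>0$ by Ferber, Fox and Jain \cite{FFJ}, and to $O(\sqrt\Delta\log^4\Delta)$ by Lang and Postle \cite{LP}. The order $\sqrt\Delta$ is a natural limit for these methods, since it is the size of the random fluctuations in a degree. Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser \cite{CDGHMM} passed this limit for graphs that are not too sparse, by showing that every graph on $n$ vertices satisfies
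\begin{equation}\label{eq:logn}
\la(G)\le\frac\Delta2+O(\log n).
\end{equation}
The conjecture is also known for various special classes; see the references in \cite{CDGHMM}, and \cite{DK} for random graphs. To our knowledge, the bound of Lang and Postle has remained the best one in terms of $\Delta$ alone. Our main result improves its error term exponentially, and it implies \eqref{eq:logn}.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that every graph $G$ of maximum degree at most $\Delta$, where $\Delta\ge2$, satisfies
\[
\la(G)\le\frac\Delta2+C\log\Delta .
\]
\end{theorem}

\begin{remark}
We do not prove Conjecture~\ref{conj}, or even an error term $O(1)$. Our argument loses a logarithm in two separate places: it has $\Theta(\log\Delta)$ phases, each of which wastes at least a constant number of forests, and the first phase alone is allowed to waste $\Theta(\log\Delta)$. Unlike \cite{FFJ}, we make no algorithmic claim.
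\end{remark}

\subsection{The general proof scheme}

Orient $G$ so that in- and out-degrees are about $\Delta/2$. As in \cite{CDGHMM}, we remove one random, almost spanning linear forest at a time. A vertex that is an endpoint of many of these forests ends up with excess degree. In \cite{CDGHMM} the excess is controlled by a union bound, which is the source of the term $\log n$. We replace the union bound by the following three steps.

\begin{enumerate}[(i)]
\item \emph{A local distribution.} When the remaining degree is $d$, we sample a union of directed paths and cycles from a hard-core distribution on matchings with uniform marginals. Its correlations die out at distance $O(d\log\Delta)$. It may have about $\log d$ cycles per $d$ vertices, which is too many, but a switching argument shows that most of them can be spliced into longer components.

\item \emph{An online local lemma.} A ball of this radius is far too large for the usual local lemma. However, in any one round only a few places in a ball have accumulated much excess. We protect these places individually and the others on average (Lemma~\ref{online}). This bounds the average excess over large sets, though not the excess of individual vertices.

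\item \emph{From averages to maxima.} We remove the excess by discarding edges of a reserved graph with small codegrees. The bounds on averages let us do so in such a way that the discarded edges have an orientation with small in-degrees (Lemma~\ref{phase}). P\'osa rotations then make the out-degrees small as well (Lemma~\ref{posa}).
\end{enumerate}

The reserved graphs become more spread out as the degree falls. As a result, the $i$th halving of the degree wastes only $O(1+e^{-\Omega(i)}\log\Delta)$ forests.

Several ingredients are borrowed. Using hard-core distributions with prescribed marginals together with the local lemma, one matching at a time, is Kahn's method for colouring multigraphs \cite{Kahn}. Our correlation decay estimate is a weighted form of that of Bayati, Gamarnik, Katz, Nair and Tetali \cite{BGKNT}. The rotation argument goes back to P\'osa \cite{Posa}, and rotations were applied to linear arboricity in \cite{CDGHMM}.

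\section{Auxiliary lemmas}

Throughout, $G$ is a graph on $V$ of maximum degree at most $\Delta$, where $\Delta$ is sufficiently large, and $L=\log\Delta$ is the natural logarithm. All implied constants are absolute. Distances are measured in $G$, so a ball of radius $j$ has at most $\Delta^{j+1}$ vertices. A set $\cC\subseteq V$ is \emph{separated} if its vertices are at pairwise distance more than $50$. We write $x_+=\max(x,0)$, $\ip\phi f=\sum_v\phi(v)f(v)$ and $\|\phi\|=\sum_v|\phi(v)|$.

\subsection{Probabilistic estimates}

We use the following standard forms of Chernoff's inequality and the Lov\'asz local lemma.

\begin{lemma}\label{chernoff}
Let $Z_i\in[0,1]$ be random variables with $\E\prod_{i\in S}Z_i\le\prod_{i\in S}p_i$ for every set $S$ of indices. Then $\Pr[\sum Z_i\ge2\sum p_i+m]\le e^{-m}$.
\end{lemma}

\begin{proof}
We have $\E e^{\sum Z_i}\le\E\prod(1+2Z_i)\le e^{2\sum p_i}$. Apply Markov's inequality.
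\end{proof}

\begin{lemma}[see \cite{AS,MR}]\label{LLL}
Consider finitely many events, each determined by some of a family of independent variables. Suppose that for each event, the events sharing a variable with it (itself included) have total probability at most $1/4$. Then with positive probability none of the events occurs.
\end{lemma}

The next consequence is a weighted variant of the independent transversal lemma in \cite{Alon}. Given random sets $S_i$, call $\sum_i\Pr[x\in S_i]$ the \emph{congestion} of $x$.

\begin{lemma}\label{disjoint}
Let $S_1,\dots,S_n$ be independent random subsets of a finite set, each of size at most $k$. If every congestion is at most $1/(8k)$, then with positive probability the sets are pairwise disjoint.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{LLL} to the events $\{S_i=S,\ S_j=S'\}$ with $i\ne j$ and $S\cap S'\neq\emptyset$. Those involving a given index have total probability at most $1/8$.
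\end{proof}

\subsection{An online local lemma}

Fix positive integers $T\le\Delta$ and $r\le\Delta^2$. Let $(\xi_v)_{v\in V}$ be finitely valued random variables, not necessarily independent. An event is \emph{far from} $\cC$ if it has positive probability and is determined by the $\xi_v$ with $v$ at distance more than $r$ from $\cC$. A family of events $(E_c)_{c\in V}$ is \emph{$m$-rare} if
\[
\Pr\Big[\bigcap_{c\in\cC}E_c\Bigm|\cB\Big]\le e^{-m|\cC|}
\]
for every separated set $\cC$ and every event $\cB$ far from $\cC$.

Consider a game with $T$ rounds. In each round an adversary, who knows the past, presents variables $(\xi_v)$ and nonnegative variables $(Y_c)_{c\in V}$. Each $Y_c$ must be determined by the $\xi_v$ within distance $r$ of $c$, and the events $Y_c>m$ must be $m$-rare for every integer $m\ge L$. We then choose an outcome of positive probability.

\begin{lemma}\label{online}
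We can play so that, for every $c\in V$, the values of $Y_c$ in the $T$ rounds sum to $O((T+r)L)$.
\end{lemma}

\begin{proof}
Let $m$ range over the integers that are at least $1000L$. Give each $c$ a weight $\sigma_c$, initially $\frac12\Delta^{-2r-1}$. After each round, multiply $\sigma_c$ by $e^{m/10}$ for the largest $m$ with $Y_c>m$, if there is one. We will show that if every ball of radius $2r$ has weight at most $1$, then some outcome increases the weight of every such ball by at most $1/(2\Delta)$. Then $\sigma_c\le1$ at the end of the game, and the lemma follows on taking logarithms.

Partition $V$ into at most $\Delta^{51}$ separated classes. We define two kinds of bad events $E$, each with a number $p(E)$.
\begin{enumerate}[(a)]
\item For $c,m$ with $\sigma_c>e^{-m/2}$, the event $Y_c>m$. Put $p(E)=2e^{-m}\le2\sigma_ce^{-m/2}$.
\item For each $m$, each class and each ball of radius $2r$, the event $\sum\sigma_c\mathbf 1[Y_c>m]>e^{-m/4}$, where the sum is over those $c$ in both the class and the ball that have $\sigma_c\le e^{-m/2}$. Put $p(E)=\exp(1-e^{m/4})$.
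\end{enumerate}
Only finitely many of these events are nonempty. If none occurs, each ball gains at most $\Delta^{51}\sum_me^{m/10-m/4}\le1/(2\Delta)$. The bad events that involve some $\xi_v$ within distance $r$ of a given vertex satisfy
\begin{equation}\label{eq:sum}
\sum p(E)\le\sum_m\Big(2e^{-m/2}+\Delta^{4r+52}\exp(1-e^{m/4})\Big)\le\frac14 .
\end{equation}

We now adapt the usual proof of the local lemma (compare \cite{HSS}). For a finite set $\cS$ of bad events, let $\overline\cS$ be the event that none of them occurs. We claim that $\Pr[\overline\cS]>0$ and that
\begin{equation}\label{eq:ind}
\Pr[Y_c>m\text{ for all }c\in\cC\mid\overline\cS]\le(2e^{-m})^{|\cC|}
\end{equation}
for all $m$ and all separated $\cC$. Suppose this holds for every proper subset $\cS'$ of $\cS$. Then $\Pr[E\mid\overline{\cS'}]\le p(E)$ for every bad event $E$. This is immediate for (a), and for (b) it follows from Lemma~\ref{chernoff} with $Z_c=e^{m/2}\sigma_c\mathbf 1[Y_c>m]$. In particular $\Pr[\overline\cS]>0$. Let $\cS_1$ consist of the events of $\cS$ that involve some $\xi_v$ within distance $r$ of $\cC$, and let $\cS_2=\cS\setminus\cS_1$. By \eqref{eq:sum},
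\[
\Pr[\overline{\cS_1}\mid\overline{\cS_2}]\ge\prod_{E\in\cS_1}(1-p(E))\ge2^{-|\cC|}.
\]
Since $\overline{\cS_2}$ is far from $\cC$, this gives \eqref{eq:ind} and completes the induction.
\end{proof}

\subsection{Vizing's theorem and rotations}

Vizing's theorem \cite{Vizing} says that the edges of a graph of maximum degree $k$ can be partitioned into $k+1$ matchings. It is normally applied to the edges left over by the forests. The next lemma shows that it is enough to bound the in-degrees of an orientation of these edges.

\begin{lemma}\label{posa}
Suppose that $G$ has maximum degree at most $2q$, and that $E(G)$ is partitioned into $q$ linear forests and an oriented graph $R$ with all in-degrees at most $k$. Then $\la(G)\le q+4k+1$.
\end{lemma}

\begin{proof}
Choose such a partition minimizing $\sum_v(d_R^+(v)-3k)_+$. By Vizing's theorem it suffices to show that this sum is zero. Suppose that $d^+_R(v_0)>3k$. Then $v_0$ has degree at most $1$ in one of the forests, say $F$. Call $v_0$ \emph{active}.

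Let $v$ be active and let $v\to u$ be an arc of $R$. Move $vu$ into $F$. If the result is not a linear forest, we can make it one by removing another edge $uw$ at $u$, taken on the cycle if a cycle was formed. We then put the arc $w\to u$ into $R$ and make $w$ active in place of $v$. Call this a rotation with \emph{pivot} $u$. A sequence of rotations preserves all in-degrees and moves one unit of out-degree from $v_0$ to the active vertex. By minimality, therefore, an edge $uw$ must always be removed, and every vertex in the set $S$ of vertices that can become active originally had out-degree at least $3k$.

Let $S'$ consist of $S$ and its neighbours in the original forest $F$, so that $|S'|\le3|S|$. A vertex $u\notin S'$ can never be a pivot, because the first rotation with pivot $u$ would activate one of its original $F$-neighbours. So the arcs into $u$ never change, and hence none of them starts in $S$. Thus more than $3k|S|$ original arcs end in $S'$, which contradicts the bound on in-degrees.
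\end{proof}

\subsection{Random edge partitioning}

To an oriented graph we associate a bipartite graph with two \emph{ports} $v^+,v^-$ for each vertex $v$, and an edge $u^+v^-$ for each arc $u\to v$. We identify these edges with the arcs. The \emph{codegree} of an oriented graph is the largest number of common out-neighbours of two distinct vertices.

\begin{lemma}\label{split}
Let $R$ be an oriented subgraph of $G$ of codegree at most $b$, where $b\ge\Delta^{1/10}$. Then $R$ can be split into two spanning subgraphs of codegree at most $b/3$, in each of which every in- and out-degree is within $3/2$ of half its value in $R$.
\end{lemma}

\begin{proof}
Decompose the bipartite graph into cycles and paths so that each port is an end of at most one path. On each cycle or path with at least $2\Delta$ ports, divide the ports into intervals of between $\Delta$ and $2\Delta$ ports. Each port lies in at most $\Delta$ intervals, so by Hall's theorem the intervals have distinct representatives. Cut at the representatives. The resulting pieces are paths and even cycles with at most $4\Delta$ edges, and each port is an end of at most three of them.

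Assign the edges of each piece alternately to the two subgraphs, using an independent random bit for each piece. The degree condition always holds. A common out-neighbour of two vertices remains one in a given subgraph with probability at most $1/4$. The number that remain depends on at most $2b$ bits, each of which changes it by at most $4$. By the Azuma--Hoeffding inequality \cite{AS}, it exceeds $b/3$ with probability $e^{-\Omega(b)}$. Each such event shares a bit with $\Delta^{O(1)}$ others, so Lemma~\ref{LLL} applies.
\end{proof}

\subsection{Avoiding short cycles}

Our key lemma finds many linear forests while controlling local averages of the excess degree. Its parameters are an integer $D$ and a real number $g$, with
\begin{equation}\label{eq:par}
\Delta^{1/3}\le D\le\Delta,\qquad1\le g\le L,\qquad K=L/g,\qquad s=g^{2000}.
\end{equation}
Roughly, it says that the average excess over sets of size $sD$ is $O(K)$.

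\begin{lemma}\label{key}
Assume \eqref{eq:par}. Let $J\subseteq G$ have maximum degree at most $2D$, and let $T\le D/2$ be a positive integer. For each $c\in V$, let $\phi_c:V\to[0,1]$ be supported within distance $4$ of $c$ and satisfy $\|\phi_c\|\le sD$. Then we can remove $T$ edge-disjoint linear forests from $J$ so that, in the remaining graph $J'$, the excess $h(v)=(d_{J'}(v)-2(D-T))_+$ satisfies
\[
\ip{\phi_c}h=O(KsD)\qquad\text{for all }c\in V.
\]
\end{lemma}

The proof occupies Appendix~\ref{app}.

\section{Proof of the main result}

We first describe a single phase, in which a reserved graph $R$ is used to remove the excess left by Lemma~\ref{key}. We then iterate.

\subsection{One phase}

\begin{lemma}\label{phase}
Assume \eqref{eq:par}, and let $p$ be an integer with $2^{-13}D\le p\le2^{-10}D$. Let $J$ and $R$ be edge-disjoint spanning subgraphs of $G$. Suppose that $J$ has maximum degree at most $2D$, and that $R$ is oriented, with all in- and out-degrees in $[p/2,p]$ and codegree at most $2D/s$. Then $J\cup R$ can be partitioned into $2p$ linear forests, a graph of maximum degree at most $2(D-p)$, and an oriented graph with in-degrees $O(K)$.
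\end{lemma}

\begin{proof}
Let $P$ be the adjacency matrix of $J$ divided by $2D$. Put $\pi_c(w)=|N_R^+(c)\cap N_R^+(w)|/p^2$ for $w\ne c$, and $\pi_c(c)=0$. Then $\|\pi_c\|\le1$ and $\max\pi_c=O(1/(sD))$. We may therefore apply Lemma~\ref{key} with $T=2p$ and with $\phi_c$ a small constant multiple of $sD(I+P+P^2)\pi_c+\mathbf 1_{N_J(c)}$. We obtain forests $F_1,\dots,F_T$, a graph $J'$ and an excess $h\le4p$ such that
\begin{equation}\label{eq:h}
\ip{\pi_c}{h+Ph+P^2h}=O(K)\quad\text{and}\quad(Ph)(c)=O(Ks)\qquad\text{for all }c.
\end{equation}
The degree of $v$ in $J'\cup R$ is at most $2(D-p)+h(v)$, so our task is to lower it by $h(v)$.

Call $v$ \emph{heavy} if $h(v)\ge p/1000$, and \emph{light} otherwise. Let $\zeta(u)$ be the number of heavy $J$-neighbours of $u$. Then $\zeta=O(Ph)\le L^{O(1)}$, so each heavy vertex has at least $D$ light neighbours in $J'$. To each vertex $v$ we assign $h(v)$ independent random \emph{jobs}. A \emph{discard at $w$} is the removal of an arc of $R$ leaving $w$, chosen in a way specified below.
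\begin{itemize}
\item If $v$ is light, each job is a discard at $v$.
\item If $v$ is heavy, give each job an index $i$, using $i$ at most $2-d_{F_i}(v)$ times. This is possible because $\sum_i(2-d_{F_i}(v))\ge h(v)$. The job picks a uniformly random light $J'$-neighbour $u$ of $v$. It moves the $F_i$-edges at $u$ into $J'$, moves $vu$ into $F_i$, and makes one discard at $u$ and one at each original $F_i$-neighbour of $u$.
\end{itemize}
The expected number of jobs that pick a given edge $vu$ is at most $4p/D\le2^{-8}$. The expected number that pick a given pair $(u,i)$ is at most $2\zeta(u)/D$. An edge $uw$ lies in at most one forest, so the expected number $f(w)$ of discards at $w$ satisfies
\[
f\le h\mathbf 1_{\rm light}+\zeta+4P\zeta .
\]
Hence $f\le p/500$ and, by \eqref{eq:h}, $\ip{\pi_c}f=O(K)$.

Put $\bar f(u)=\frac1p\sum_{w\in N_R^-(u)}f(w)$. For every $c$ we have
\[
\sum_{u\in N_R^+(c)}\bar f(u)\le p\ip{\pi_c}f+f(c)=O(Kp).
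\]
So there is an integer $k=O(K)$ such that every vertex has at least $p/4$ out-neighbours $u$ with $\bar f(u)\le k/256$. Each discard chooses uniformly an arc to such an out-neighbour $u$, together with a uniformly random \emph{slot} in $\{u\}\times[k]$. The expected number of uses is at most $4\max f/p\le1/125$ for an arc, and at most $4\bar f(u)/k\le1/64$ for a slot.

Associate with each job the set consisting of its arcs and slots and, if $v$ is heavy, its edge $vu$ and its pair $(u,i)$. These sets have size at most $8$, and all congestions are at most $1/64$. By Lemma~\ref{disjoint} we may take them to be disjoint. Perform all the jobs simultaneously. In $F_i$ we have isolated some light vertices and attached each of them as a leaf to a heavy vertex with spare degree, so $F_i$ is still a linear forest. Each job of $v$ lowers the degree of $v$ in $J'\cup R$ by one and raises no other degree. Finally, a job discards at most three arcs, so the discarded arcs have in-degrees at most $3k$.
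\end{proof}

\subsection{Proof of Theorem~\ref{main}}

We use induction on $\Delta$. Vizing's theorem handles bounded $\Delta$ if $C$ is large. For large $\Delta$, increase $\Delta$ by at most one and pass to a supergraph, so that $G$ is regular of degree $\Delta=2k$. Let $H_0$ be an Eulerian orientation of $G$, and let $n=\lfloor\frac12\log_2\Delta\rfloor$.

For $i=1,\dots,n$, use Lemma~\ref{split} to split $H_{i-1}$ into $G_i$ and $H_i$. Both have in- and out-degrees $k/2^i\pm3$ and codegree at most $k/3^i$. For $i\ge2$, split $G_i$ further into $2^{11}$ \emph{parts} with in- and out-degrees $k/2^{i+11}\pm3$. The lemma applies throughout, since $3^n\le\Delta^{0.8}$.

Start with $J=G_1$ and $D=\lceil k/2\rceil+3$, and go through the parts of $G_2,\dots,G_n$ in order. For a part $R$ of $G_i$, apply Lemma~\ref{phase} with
\[
p=\lceil k/2^{i+11}\rceil+3,\qquad g=\min\{L,(3/2)^{i/2000}\}.
\]
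Then replace $J$ by the resulting graph of maximum degree at most $2(D-p)$, and $D$ by $D-p$. While we treat $G_i$ we have $k/2^i-O(i)\le D\le k/2^{i-1}+4$ and $s\le(3/2)^i$, so the hypotheses of the lemma hold. The union of all the oriented graphs produced has in-degrees
\[
O\Big(\sum_{i\le n}\big(1+(2/3)^{i/2000}L\big)\Big)=O(L).
\]

Let $q$ be the number of forests removed. Each phase increases $q+D$ by $p$, so at the end $q+D=k-k/2^n+O(L)$. The remaining graph $J\cup H_n$ has maximum degree at most $\Delta'=2D+2\lceil k/2^n\rceil+6=O(\sqrt\Delta)$, and $q+\Delta'/2\le k+O(L)$. By induction, $J\cup H_n$ splits into at most $\Delta'/2+\frac23CL$ linear forests. Add empty forests, if necessary, so that there are at least $k$ in all. Lemma~\ref{posa} now gives
\[
\la(G)\le\frac\Delta2+\frac23CL+O(L),
\]
where the implied constant does not depend on $C$. For large $C$ this completes the induction. \qed

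\appendix
\section{Proof of Lemma~\ref{key}}\label{app}

Section~\ref{s:round} reduces the lemma to a tail bound for one random matching. Section~\ref{s:measure} defines this matching and bounds the number of ports it misses. Section~\ref{s:switch} sets up a switching argument, which Sections~\ref{s:crude} and~\ref{s:fine} use to bound the number of cycles.

\subsection{Reduction to one round}\label{s:round}

Orient $J$ so that all in- and out-degrees are at most $D$, and call the result $J_D$. We play one round for each $d=D,D-1,\dots,D-T+1$. It starts from an oriented graph $J_d$ with in- and out-degrees at most $d$.

We first embed $J_d$ in an oriented graph $H$ in which all in- and out-degrees equal $d$. For each $i\in\mathbb Z_{2\Delta+1}$, take a copy of $J_d$ on vertices $(v,i)$ and a reversed copy on vertices $(v,i)'$. Add the arcs $(v,i)\to(v,i+j)'$ for $1\le j\le d-d^+(v)$, and $(v,i-j)'\to(v,i)$ for $1\le j\le d-d^-(v)$. Distances between vertices or ports of $H$ are those between the underlying vertices of $G$. In particular, the ends of an arc are at distance at most $1$.

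Identify $J_d$ with one of its unreversed copies, and extend $\phi_c$ by zero. Let $W$ be the operator that averages a function over the $2d$ neighbours of a vertex of $H$, and put
\[
\psi_c=\tfrac15\textstyle\sum_{i=0}^4W^i\phi_c,\qquad\rho=K/d,\qquad r=\lceil4gD\rceil.
\]
Then $\psi_c\le1$, $\|\psi_c\|=\|\phi_c\|\le2sd$, and $\psi_c$ is supported within distance $8$ of $c$. We set $\psi_c(v^\pm)=\psi_c(v)$.

Let $B$ be the bipartite graph on the ports of $H$. We write $N$ for neighbourhoods in $B$ and $N^\pm$ for neighbourhoods in $H$. A matching $M$ of $B$ is a disjoint union of directed paths and cycles of $H$. We need the following terms.
\begin{itemize}
\item A \emph{hole} is a port not covered by $M$, and $t(a)$ is the number of holes in $N(a)$.
\item The \emph{mass} $y(v)$ of a vertex is $1/\ell$ if it lies on a cycle of length $\ell\le d/10$, and $0$ otherwise. The mass $y(S)$ of a set is the sum over its vertices.
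\item For a cycle of length $\ell$, put $z=z(\ell)=1/(\rho\ell)$. The cycle is \emph{short} if $z\ge10^{10}$. Note that $\ell z\le d$.
\item For an edge $e=ab$ of $B$, let $\Gamma(e)$ be the set of edges of $B$ between $N(b)$ and $N(a)$. Then $f\in\Gamma(e)$ if and only if $e\in\Gamma(f)$. If $e$ lies on a cycle of $M$ of length $\ell$, a \emph{host} of $e$ is an arc of $M\cap\Gamma(e)$ that is not on a cycle of length at most $1000\ell$.
\item An arc on a short cycle is \emph{mergeable} if it has at least $d/\sqrt z$ hosts and $y(N^+(x))\le d^{1/3}$ for every in-neighbour $x$ of its head.
\item $U$ is the set of vertices $v_0$ on short cycles $v_0v_1v_2\cdots$ for which $v_1v_2$ is not mergeable.
\end{itemize}
The loss near $c$ will be measured by
\[
X_c=\sum_{\text{holes }a}\psi_c(a)+\sum_{v\in U}\phi_c(v)y(v).
\]

\begin{lemma}\label{merge}
For every matching $M$ there are a linear forest $F\subseteq H$ and a set $Q$ of arcs such that $F\cup Q$ covers every port and $\ip{\phi_c}{d_Q}=O(X_c+sK)$ for all $c$.
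\end{lemma}

\begin{proof}
Call a cycle \emph{merging} if it is short and at least a quarter of its arcs are mergeable. On every other cycle we select some \emph{candidate} arcs. If the cycle is short, these are its arcs with both ends in $U$, and they make up more than half of it. Otherwise we take any $\lceil10^{-10}/\rho\rceil$ of its arcs. Divide the candidates of each cycle into blocks of size $2$ or $3$, and let every other arc of $M$ be a block by itself.

For each merging cycle, choose uniformly a mergeable arc $e$ and then a host $f$ of $e$. Associate with the cycle the block of $f$ and, if the cycle is longer than $1000$, also the block of $e$. If an arc with tail $x$ can be chosen as a host, then the expected number of times this happens is at most $4y(N^+(x))/\sqrt d\le4d^{-1/6}$. So every block has congestion at most $12d^{-1/6}+4/1000\le1/16$. By Lemma~\ref{disjoint}, and since no host lies on a cycle of length at most $1000$, we may assume that all chosen arcs are distinct and lie in distinct blocks.

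Treat the merging cycles in order of increasing length, each time replacing $e=ab$ and $f=a'b'$ by $ab'$ and $a'b$. Since $f$ originally lay on a path or a longer cycle, this splices a cycle into a different component. The holes do not change. Every cycle that remains has grown from a non-merging cycle and retains at least half of its candidates. Move one of these, chosen uniformly, into $Q$. This leaves a linear forest $F$. For each hole, also put a uniformly random arc at that hole into $Q$.

Now $\ip{\phi_c}{d_Q}$ is at most a sum of independent variables in $[0,2]$ with total mean $O(X_c+\rho\|\phi_c\|)$. By Lemma~\ref{chernoff}, and since $L\le sK$, the required bound fails with probability at most $\Delta^{-100}$. Each of these events involves at most $\Delta^8$ choices, and each choice affects at most $\Delta^8$ events. Apply Lemma~\ref{LLL}.
\end{proof}

For a random matching $M$ and $v\in V$, let $\xi_v$ be the set of arcs of $M$ whose tails are copies of $v$. Then $X_c$ is determined by the $\xi_v$ within distance $d+20\le r$ of $c$.

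\begin{proposition}\label{tail}
There are an absolute constant $C_0$ and a random matching of $B$ such that, for every integer $m\ge L$, the events $X_c>C_0(sK+sm/g^2)$ are $m$-rare.
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{key}]
In each round choose $M$ by the strategy of Lemma~\ref{online}, with $Y_c=(g^2/s)(X_c/C_0-sK)_+$. Take $F$ and $Q$ from Lemma~\ref{merge}. The forest of this round is $F\cap J_d$, and we continue with $J_{d-1}=J_d\setminus(F\cup Q)$, whose in- and out-degrees are at most $d-1$. At the end, $h$ is at most the sum of the functions $d_Q$ over all rounds. Therefore
\[
\ip{\phi_c}h=O\big(TsK+(s/g^2)(T+r)L\big)=O(KsD).\qedhere
\]
\end{proof}

It remains to prove Proposition~\ref{tail}.

\subsection{The random matching and its holes}\label{s:measure}

Choose $M$ with probability proportional to $w(M)=\prod_{e\in M}w_e$, where the weights $w_e>0$ are such that $\Pr[e\in M]=(1-\rho)/d$ for every $e$. Such weights exist because this vector of marginals is interior to the matching polytope of $B$. Indeed, $\log\sum_Mw(M)-\frac{1-\rho}d\sum_e\log w_e$ then attains its minimum, and any minimizer will do. Each port is a hole with probability $\rho$. Put $\lambda=1/(d\rho^2)=d/K^2$.

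\begin{lemma}\label{measure}
\begin{enumerate}[(a)]
\item We have $w_e\le\lambda$ for every $e$, and $\sum_{e\ni a}\lambda/w_e\le4d$ for every port $a$.
\item Let $S$ be a set of ports on one side of $B$, all within distance $20$ of $\cC$. If $\cB$ is far from $\cC$, then $\Pr[\text{all ports of $S$ are holes}\mid\cB]\le(2\rho)^{|S|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the standard comparison of two independent samples $M,M'$ (see \cite{vdB}). Let $I_a,I'_a$ indicate that $a$ is a hole of $M,M'$, so that $\Cov(I_a,I_b)=\frac12\E(I_a-I_a')(I_b-I_b')$. The difference $I_a-I'_a$ is nonzero exactly when $a$ is an end of a path of $M\triangle M'$. Exchanging $M$ and $M'$ on such a path preserves their joint distribution. Hence, for $a\ne b$,
\[
\Cov(I_a,I_b)=\pm\tfrac12\Pr[a,b\text{ are the ends of one path of }M\triangle M'],
\]
with a plus sign if $a$ and $b$ are on opposite sides, and a minus sign otherwise. For $e=ab$ we have $(1-\rho)/(dw_e)=\E I_aI_b\ge\rho^2$. Moreover, $\sum_{b\in N(a)}\E I_aI_b\le d\rho^2+\rho\le2d\rho^2$. This proves (a).

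For a subgraph $B'$ of $B$, with the same weights, let $\eta_{B'}(a)$ be the probability that $a$ is a hole. The negative correlation on one side holds in every subgraph, and conditioning on a hole amounts to deleting it. So in $B'$ all ports of $S$ are holes with probability at most $\prod_{a\in S}\eta_{B'}(a)$. Conditioning on all the $\xi_v$ at distance more than $r$ from $\cC$ leaves a subgraph $B'$ that agrees with $B$ for $r-25$ steps around each $a\in S$. It suffices to show that $\eta_{B'}(a)\le2\rho$.

Consider the recursion $\eta_{B'}(a)=(1+\sum_bw_{ab}\eta_b)^{-1}$, where $\eta_b=\eta_{B'-a}(b)$. Since $\sum_bw_{ab}\le\rho^{-2}$, all hole probabilities lie in $[e^{-3L},1]$. Apply the recursion twice, and view $\log\eta_{B'}(a)$ as a function of the numbers $\log\eta_{B'-a-b}(a')$. Put $x=\sum_bw_{ab}\eta_b$. By Cauchy--Schwarz, the gradient of this function at any point has $\ell_1$-norm
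\[
\frac{\sum_bw_{ab}\eta_b(1-\eta_b)}{1+x}\le\frac{x-\rho^2x^2}{1+x}\le1-\rho,
\]
where the last step uses $1+\rho^2x^2\ge\frac34+\rho x\ge\rho(1+x)$. Iterating, and using $\rho r\ge4L$, we get $|\log(\eta_{B'}(a)/\rho)|\le3L(1-\rho)^{r/2-15}\le\log2$.
\end{proof}

From now on fix an integer $m\ge1000L$. Put $A=308$ and
\[
\Psi_c=\rho\sum_{\text{ports }b}\psi_c(b)\big(1+t(b)/K\big)^A.
\]

\begin{lemma}\label{holes}
There are six $m$-rare families such that, if none of their events at $c$ occurs, then:
\begin{enumerate}[\rm(H1)]
\item $\sum_{\text{holes }a}\psi_c(a)=O(sK+m)$;
\item every set of at most $m/L$ ports within distance $15$ of $c$ has $O(m)$ holes in its neighbourhood;
\item $\Psi_c=O(sK+K(m/K)^A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Treat the holes on the two sides separately. Fix a separated set $\cC$ and condition on an event far from it. Different $c\in\cC$ concern disjoint sets of ports, and Lemma~\ref{measure}(b) applies to their union.

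For (H1), apply Lemma~\ref{chernoff} to the sum over all $c\in\cC$, with threshold $(8sK+m)|\cC|$. For (H2), there are at most $e^{18m}$ choices of the set for each $c$, and its neighbourhood has at most $md/L$ ports. Use a union bound and Lemma~\ref{chernoff} with threshold $23m|\cC|$.

For (H3), it suffices to bound $Z_c=\rho\sum_b\psi_c(b)(t(b)/K)^A$, where $b$ ranges over one side. Expand $\E\prod_{c\in\cC}Z_c^m$, writing each $t(b)^A$ as a sum over $A$-tuples in $N(b)$, and count a factor $2\rho$ for each distinct port. Let $S$ be the set of at most $Am$ ports used by the earlier copies of $Z_c$. The next copy contributes at most
\[
\rho K^{-A}\sum_b\psi_c(b)\big(2K+A+|S\cap N(b)|\big)^A=O\big(sK+K(m/K)^A\big),
\]
because
\begin{equation}\label{eq:add}
\sum_b|S\cap N(b)|^A\le d|S|^A.
\end{equation}
Markov's inequality completes the proof.
\end{proof}

\subsection{Switchings}\label{s:switch}

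Say that $M'$ is \emph{close to $M$ at $c$} if, within distance $20$ of $c$,
\begin{itemize}
\item the two matchings differ in at most $20m$ arcs, and
\item the vertices on \emph{destroyed} cycles (cycles of $M$ but not of $M'$) have mass at most $33m$ in $M$.
\end{itemize}
Such an $M'$ has at most $40m$ new holes within distance $19$ of $c$. So if $M$ satisfies (H2) or (H3), then so does $M'$, with a larger constant. For (H3) this follows from \eqref{eq:add}. We call the weakened conditions (H2$'$) and (H3$'$).

A \emph{rule at $c$} is a system of rates $q(M,M',S)\ge0$, where the \emph{label} $S$ is empty or consists of one port $v^+$. Whenever a rate is positive, we require that:
\begin{itemize}
\item $M'$ arises from $M$ by deleting at most $11$ arcs and adding at most $9$, all within distance $20$ of $c$;
\item every hole of $M$ is a hole of $M'$, and $S$ consists of holes of $M'$ that are not holes of $M$.
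\end{itemize}
The \emph{forward rate} at $M$ is $\sum_{M',S}q(M,M',S)$. The rule has \emph{backward rate} at most $\beta$ if there are numbers $\beta_S$ with
\[
\sum_Mw(M)q(M,M',S)\le\beta_S\,w(M')\ \text{ for all }M',S,\qquad\text{and}\qquad\sum_S\beta_S(2\rho)^{|S|}\le\beta.
\]

\begin{lemma}\label{switch}
Suppose that each $c$ has a rule with backward rate at most $\beta$, where $\beta>0$. Let $E_c$ be the event that this rule has forward rate at least $e^3\beta$ at every matching close to $M$ at $c$. Then $(E_c)$ is $m$-rare.
\end{lemma}

\begin{proof}
Let $\cC$ be separated, $n=|\cC|$, and $\cB$ far from $\cC$. Start from $M\in\cB\cap\bigcap_{c\in\cC}E_c$ and go through $\cC$ in a fixed order. Skip $c$ if the cycles destroyed so far have mass more than $22m$ within distance $20$ of $c$. Otherwise apply the rule at $c$ a total of $m$ times, choosing transitions with probability proportional to their rates. A step destroys mass at most $11$. So the current matching stays close to $M$ at $c$ during these steps, and each transition has probability at most $q/(e^3\beta)$. For the same reason, at most $n/2$ vertices are skipped.

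The final matching lies in $\cB$. The labels are disjoint and consist of holes of this matching. Fix the set of skipped vertices and the labels $S_1,S_2,\dots$. Summing backwards over the steps and using Lemma~\ref{measure}(b), we see that the corresponding runs contribute at most
\[
\prod_i\frac{\beta_{S_i}(2\rho)^{|S_i|}}{e^3\beta}
\]
to $\Pr[\bigcap_cE_c\mid\cB]$. The total is at most $2^ne^{-3mn/2}\le e^{-mn}$.
\end{proof}

Our rules are built from simpler random operations, which need not be defined on every matching. Such an operation has \emph{cost} at most $\gamma$ at $M'$ if $\sum_Mw(M)\Pr[M\mapsto M']\le\gamma w(M')$. Bounds on costs multiply under composition.

\emph{Deleting} a specified arc costs at most $\lambda$.

\emph{Filling} a specified hole $a$, with threshold $\theta$, is allowed when $t(a)\le d/10$ and at most $d/5$ ports $b\in N(a)$ have $t(b)>\theta$. We may declare up to $d/10$ arcs of the matching to be protected. By Lemma~\ref{measure}(a), at least $d/2$ ports $b\in N(a)$ have $t(b)\le\theta$ and $w_{ab}\ge\lambda/40$, and are covered by an unprotected arc $a'b$. Choose one uniformly and replace $a'b$ by $ab$. This does not change $t(b)$. The result determines $b$, and $a'$ is one of at most $\theta$ holes adjacent to $b$. So the cost is at most $80\theta/d$, however the protected arcs were chosen.

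\subsection{Counting all cycles}\label{s:crude}

\begin{lemma}\label{crude}
There are two $(m/2)$-rare families such that, if neither of their events at $c$ occurs and {\rm(H2)} holds, then:
\begin{enumerate}[\rm(C1)]
\item $y(N^+(x))=O(gm)$ for every vertex $x$ within distance $7$ of $c$;
\item $\ip{\phi_c}y=O(sm/g^2)$, provided that $m\ge2g^3L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\theta\ge1$ and a function $\phi\ge0$ supported within distance $8$ of $c$. For a vertex $v$ with $y(v)>0$, let $u$ be its successor on its cycle. Call $v$ \emph{blocked} if $t(u^-)>d/10-1$, or if more than $d/5$ neighbours $b$ of $u^-$ have $t(b)>\theta-1$. Consider the following rule. For each unblocked $v$, at rate $\phi(v)y(v)$, delete $vu$ and fill $u^-$, protecting the rest of the cycle. The label is $\{v^+\}$.

The result, the label and the length $\ell$ of the cycle determine $u$, which lies $\ell-1$ steps before $v$. Since $\sum_{3\le\ell\le d}1/\ell\le L$, we may take $\beta_{\{v^+\}}=80\phi(v)L\lambda\theta/d$. The backward rate is thus
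\begin{equation}\label{eq:back}
O(\theta g\|\phi\|/d).
\end{equation}
Let $C_1m$ be the bound in (H2$'$).

(C1) is trivial if $C_1m>d/20$. Otherwise take $\phi=\mathbf 1_{N^+(x)}$ and $\theta=C_1m+1$. In a matching close to $M$ no vertex of $N^+(x)$ is blocked, so the forward rate is at least $y(N^+(x))-33m$. Apply Lemma~\ref{switch} and \eqref{eq:back}, with a union bound over the at most $\Delta^{10}\le e^{m/2}$ choices of $x$ for each $c\in\cC$.

For (C2), let $j=\lceil g^3\rceil\le m/L$. If $2C_1m/j>d/20$, the bound follows from $\|\phi_c\|\le2sd$. Otherwise take $\phi=\phi_c$ and $\theta=2C_1m/j+1$. Consider a matching close to $M$, and call a port within distance $15$ of $c$ \emph{crowded} if it is adjacent to more than $2C_1m/j$ holes.

There are at most $jd$ crowded ports. To see this, greedily choose ports within distance $15$ of $c$, each adjacent to more than $C_1m/j$ holes that are not adjacent to earlier choices. By (H2$'$) this stops in fewer than $j$ steps, and the chosen ports are adjacent to at most $C_1m$ holes in all. Each crowded port is adjacent to more than $C_1m/j$ of these holes, and the claim follows by counting edges.

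Now consider the blocked vertices $v$ in the support of $\phi_c$ that lie on surviving cycles of $M$. By (C1), those for which $u^-$ has more than $d/5$ crowded neighbours have mass at most $(5/d)\cdot jd\cdot O(gm)$. For the others, $t(u^-)>d/10-1$. This makes $u^-$ crowded and forces $d=O(m)$, so there are $O(jm)$ of them. The forward rate is therefore at least $\ip{\phi_c}y-O(jgm)$. By Lemma~\ref{switch} and \eqref{eq:back}, outside an $m$-rare family we have $\ip{\phi_c}y=O(sgm/j+jgm)=O(sm/g^2)$.
\end{proof}

\subsection{Counting cycles that cannot be merged}\label{s:fine}

For smaller $m$ we must use the definition of $U$. There are two ways for an arc $e$ to have few hosts. If $\Gamma(e)$ is small, we gain because few such arcs can close a given path into a cycle. If $\Gamma(e)$ is large, we gain because there are many ways to insert a host and few ways to remove one.

\begin{lemma}\label{fine}
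Let $m<2g^3L$. There is an $m$-rare family such that, if its event at $c$ does not occur and {\rm(H2), (H3)} and {\rm(C1)} hold, then
\[
\sum_{v\in U}\phi_c(v)y(v)=O\big(sK+K(m/K)^A\big).
\]
\end{lemma}

\begin{proof}
For a port $a$, let $\tau(a)$ be the average of $1+t(b)/K$ over $b\in N(a)$.

\medskip\noindent\textbf{The rule.}
The rule has empty labels and acts only on matchings that satisfy (H2$'$) and (H3$'$). In these, $t=O(m)=O(L^4)$ within distance $15$ of $c$. Let $v_0v_1v_2v_3$ be consecutive vertices on a short cycle of length $\ell$, with $v_3=v_0$ if $\ell=3$. Suppose that $e=v_1v_2$ has fewer than $2d/\sqrt z$ hosts. Put $\kappa=z^{-1/10}$, and call $e$ \emph{rich} if $|\Gamma(e)|\ge\kappa d^2$. At rate $\phi_c(v_0)/\ell$ we perform two steps.

\emph{Step 1, performed only if $e$ is rich.} Write $e=ab$. Exclude the edges $f=a'b'\in\Gamma(e)$, where $a'\in N(b)$ and $b'\in N(a)$, for which one of the following holds:
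\begin{enumerate}[(i)]
\item $f$ is in the matching, or $a'$ or $b'$ is a hole;
\item $f$ meets the cycle of $e$, or the matching has a path of length at most $1000\ell$ from the head of $f$ to its tail;
\item $w_f<\kappa\lambda/40$;
\item $t(a')>10K\tau(b)/\kappa$;
\item $t(b')>10K\tau(a)/\kappa$.
\end{enumerate}
Each condition excludes at most $\kappa d^2/10$ edges. Indeed, (i) excludes $O(L^4d)$ and (ii) at most $1002\ell d\le1002d^2/z$. For (iii) use Lemma~\ref{measure}(a), and for (iv) and (v) use Markov's inequality. Choose $f$ uniformly from the at least $\kappa d^2/2$ remaining edges, delete the arcs at $a'$ and $b'$, and add $f$. By (ii), the cycle of $e$ is intact and $f$ is now a host of $e$.

\emph{Step 2.} Delete $v_0v_1$, $v_1v_2$ and $v_2v_3$. Fill each of their six ports $a$ once, in a fixed order, with threshold $5K$ times the current value of $\tau(a)$. Protect the rest of the cycle throughout.

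In all we delete at most $11$ arcs and add at most $7$, and no original hole is covered.

\medskip\noindent\textbf{The backward rate.}
Fix the result $M'$ and the walk $v_0v_1v_2v_3$. In $M'$ there is a path of length $\ell-3$ from $v_3$ to $v_0$. So the walk determines $\ell$, and conversely $v_0$ and $\ell$ determine $v_3$. Let $\tau$ be the largest value of $\tau(a)$ in $M'$ over the six ports. At every stage, each hole is a hole of $M'$ or one of the six ports, so the earlier values of $\tau(a)$ were at most $7\tau$. Step 2 therefore costs
\[
O\big(\lambda^3(\rho\tau)^6\big)=O(\tau^6/d^3).
\]
After Step 1, the arc $e$ has at most $2d/\sqrt z+2000\ell+1\le3d/\sqrt z$ hosts, and $f$ is one of them. Given $f$, each deleted arc joins an end of $f$ to a hole, which leaves $O(K\tau/\kappa)$ possibilities for it. Step 1 therefore costs
\[
O\Big(\frac d{\sqrt z}\cdot\frac{K^2\tau^2}{\kappa^2}\cdot\frac\lambda\kappa\cdot\frac1{\kappa d^2}\Big)=O(\kappa\tau^2).
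\]
So the walk contributes $O(\phi_c(v_0)\tau^8/(\ell d^3))$ to the backward rate, with an extra factor $\kappa$ if $e$ is rich.

First consider the walks with $\tau\le z^{1/300}$. Fix $v_0$ and $\ell$, and hence $v_3$. Suppose that $\alpha d^2$ arcs from $N^+(v_0)$ to $N^-(v_3)$ are not rich. They form a bipartite graph with $d$ ports on each side. By two applications of Cauchy--Schwarz, this graph has at least $\alpha^4d^4$ ordered pairs of edges $(e,f)$ with $f\in\Gamma(e)$. It also has at most $\alpha\kappa d^4$ such pairs, so $\alpha\le\kappa^{1/3}=z^{-1/30}$. There are at most $d^2$ rich choices of $e$, and these carry the factor $\kappa$. Hence the walks under consideration contribute
\[
O\Big(\frac{\|\phi_c\|}d\sum_{\ell\le1/\rho}\frac{z^{8/300-1/30}}\ell\Big)=O\Big(s\sum_{\ell\le1/\rho}\frac{(\rho\ell)^{1/150}}\ell\Big)=O(s).
\]

For every other walk, $\tau^8/\ell=\rho z\tau^8\le\rho\tau^A$. By convexity, $\tau^A$ is at most the sum, over the six ports $a$, of the average of $(1+t(b)/K)^A$ over $b\in N(a)$. When we sum over all walks with weights $\phi_c(v_0)/d^3$, each port $b$ receives total weight $O(\psi_c(b))$. So these walks contribute $O(\Psi_c(M'))$. The matching $M'$ has at most eight more holes than one that satisfies (H3$'$). By \eqref{eq:add}, the backward rate is $O(sK+K(m/K)^A)$.

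\medskip\noindent\textbf{The forward rate.}
Let $M$ satisfy (H2), (H3) and (C1), and let $M'$ be close to $M$ at $c$. Take $v_0\in U$ in the support of $\phi_c$. Since $gm=O(L^5)$, (C1) shows that the second condition for mergeability holds. So $e=v_1v_2$ has fewer than $d/\sqrt z$ hosts in $M$. Thus $v_0$ contributes $\phi_c(v_0)y(v_0)$ to the forward rate at $M'$, unless its cycle is destroyed or $e$ gains more than $d/\sqrt z$ hosts. The first possibility accounts for mass at most $33m$.

For the second, consider the lengths $\ell\in(\ell_0/2,\ell_0]$, where $\ell_0$ is a power of two, and put $z_0=z(\ell_0)$. A new host is either a new arc or an arc of a destroyed cycle of length at most $1000\ell_0$. There are $O(m\ell_0)$ such arcs within distance $20$ of $c$, and each lies in $\Gamma(e)$ for at most $d$ arcs $e\in M$. So $O(m\ell_0\sqrt{z_0})$ vertices are affected, with mass $O(m\sqrt{z_0})$. Moreover, none is affected unless $d/\sqrt{z_0}=O(m\ell_0)$, that is, $\sqrt{z_0}=O(m/K)$. Summing the geometric series over $\ell_0$, we find that the forward rate at $M'$ is at least
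\[
\sum_{v\in U}\phi_c(v)y(v)-O(m^2/K).
\]
The lemma now follows from Lemma~\ref{switch}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{tail}]
Let $m\ge1000L$. If $m<2g^3L$, then
\[
K(m/K)^A\le m(2g^4)^{A-1}=O(sm/g^2).
\]
So, using (H1) together with either (C2) or Lemma~\ref{fine}, we have $X_c=O(sK+sm/g^2)$ outside at most nine families, each of which is $(m/2)$-rare. Suppose this bound fails at all $n$ vertices of a separated set. Then the events of one family occur at $n/9$ or more of these vertices. Conditionally on any far event, this has probability at most $9\cdot2^ne^{-mn/18}\le e^{-mn/30}$. Applying this with $1000m$ in place of $m$ proves the proposition.
\end{proof}

\end{document}
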